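\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cnj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{qss}{Questions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Jb}{\mathbf{J}}
\newcommand{\pb}{\mathbf{p}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The symplectic s-cobordism conjecture]{Whitehead torsion, higher genus open Gromov-Witten invariants and a counterexample to a conjecture of Fukaya}
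\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya's symplectic s-cobordism conjecture predicts that two Lagrangians can be disjoined by a Hamiltonian isotopy once their Floer homology and Whitehead torsion vanish. We disprove it in every dimension. The counterexample is a pair of exact Lagrangian tori in a Liouville manifold, meeting in two points which cancel in the Floer complex. The obstruction is a count of holomorphic curves of genus one with a boundary component on each torus. We also show that it can force arbitrarily many intersection points.
\end{abstract}

\maketitle

\section{Introduction and results}
The Floer complex $CF(L_0,L_1)$ of two Lagrangian submanifolds is the Morse complex of the action functional on the space $\Pc(L_0,L_1)$ of paths from $L_0$ to $L_1$. It is generated by intersection points, so it is acyclic whenever a Hamiltonian isotopy moves $L_1$ off $L_0$. More precisely, each component of the path space contributes a based complex over the group ring of its fundamental group. These complexes must then be acyclic and have trivial Whitehead torsion.

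In finite dimensional Morse theory there is no further obstruction. By the s-cobordism theorem, all critical points on an h-cobordism of dimension at least six can be cancelled if the torsion is trivial, see Milnor \cite{Mil66}. Fukaya \cite{Fuk97} proposed that Lagrangian intersections behave in the same way. We take the statement from Charette \cite[Conjecture 1]{Cha15} and Lee \cite[\S 1.1]{Lee05}.

\begin{cnj}[Symplectic s-cobordism conjecture]
If the Floer homology of $(L_0,L_1)$ vanishes and its Whitehead torsion is trivial, then $L_0\cap\phi(L_1)=\emptyset$ for some Hamiltonian diffeomorphism $\phi$.
\end{cnj}

Charette, after computing torsion in terms of genus zero open Gromov-Witten invariants, asks whether there are invariants of higher order than torsion, and observes that the conjecture predicts there are none. In this paper we construct such an invariant for pairs of Lagrangians, using curves of negative Euler characteristic, and we use it to show that the conjecture is false.

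Torsion for Lagrangian intersections has been developed by Eliashberg--Gromov \cite{EG98}, Sullivan \cite{Sul02}, Lee \cite{Lee03} and Abouzaid--Kragh \cite{AK18}. For recent work, see Kim \cite{Kim25} and \'Alvarez-Gavela--Igusa--Sullivan \cite{AIS26}.

\subsection{Main results}
\textbf{All Lagrangians in this paper are closed, connected and embedded.} We write $\widehat X$ for the completion of a Liouville domain $X$.

The conjecture is meant for pairs whose Floer complex and torsion are defined, and the statement above leaves these hypotheses implicit. We work in the exact setting, with $\Z$-graded Floer complexes, and list the properties of the examples in full.

\begin{mainthm}\label{thm:first}
For every $n\geq2$ there are a Liouville domain $X$ of dimension $2n$ and exact Lagrangian tori $L_0,L_1\subset X$ with the following properties.
\begin{itemize}
\item[(a)] $X$ is aspherical and $\pi_2(X,L_i)=0$. The Maslov index vanishes on $H_2(X,L_0)$, on $H_2(X,L_1)$ and on every loop in $\Pc(L_0,L_1)$. If $n=3$, there is a single grading of $X$ for which both tori are graded.
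\item[(b)] $L_0$ and $L_1$ meet transversely in exactly two points. These lie in the same simply connected component of $\Pc(L_0,L_1)$, and the Floer complex is
$$0\longrightarrow\Z\xrightarrow{\ \pm1\ }\Z\longrightarrow0.$$
\item[(c)] A Lagrangian isotopy of $L_1$ makes it disjoint from $L_0$.
\item[(d)] $L_0\cap\phi(L_1)\neq\emptyset$ for every Hamiltonian diffeomorphism $\phi$ of $\widehat X$.
\end{itemize}
Moreover, $X$ embeds in a closed aspherical symplectic manifold $M$ of dimension $2n$ with $\pi_2(M,L_i)=0$, and \textnormal{(b)}, \textnormal{(c)} and \textnormal{(d)} also hold in $M$.
\end{mainthm}

By (b), Floer homology vanishes for every system of local coefficients and the torsion is trivial. By (c), there is no obstruction from differential topology either. For $n=3$ the two tori are objects of the $\Z$-graded Fukaya category of $X$, which is the setting of \cite{AK18}.

The number of intersection points that Floer theory misses is unbounded.

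\begin{mainthm}\label{thm:second}
For every $n\geq2$ and every prime $q\geq5$ there are a Liouville domain $X$ of dimension $2n$ and transverse exact Lagrangian tori $L_0,L_1\subset X$ such that:
\begin{itemize}
\item $CF(L_0,L_1)$ is the sum of $q$ copies of the complex in Theorem \ref{thm:first}\textnormal{(b)}, carried by $q$ simply connected components of the path space;
\item if $\phi$ is a Hamiltonian diffeomorphism of $\widehat X$ and $\phi(L_1)$ is transverse to $L_0$, then $L_0\cap\phi(L_1)$ has at least $2q$ points.
\end{itemize}
\end{mainthm}

Both results rest on an invariance property of open Gromov-Witten invariants. Let $F$ be a compact connected oriented surface with $\chi(F)<0$ and two boundary circles $\partial_0F,\partial_1F$. Let $\xi$ be a homotopy class of maps $(F,\partial_0F,\partial_1F)\to(M,L_0,L_1)$. We need $\xi$ to be \emph{incompressible} (Definition \ref{dfn:incomp}), which holds for instance if it has a left homotopy inverse.

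\begin{mainthm}\label{thm:third}
Let $L_0,L_1$ be disjoint Lagrangians in a closed symplectic manifold $(M^{2n},\omega)$, with $\omega$ vanishing on $\pi_2(M,L_i)$. Let $\xi$ be an incompressible class whose Maslov index satisfies $(n-3)\chi(F)+\mu(\xi)=0$. Then the number $GW(L_0,L_1;\xi)\in\Z/2$ of holomorphic curves in the class $\xi$ is well defined. If $\phi_a$, $a\in[0,1]$, is a Hamiltonian isotopy with $L_0\cap\phi_1(L_1)=\emptyset$, then
$$GW(L_0,\phi_1(L_1);\xi)=GW(L_0,L_1;\xi).$$
\end{mainthm}

The point is that $\phi_a(L_1)$ may cross $L_0$ for $0<a<1$. A stronger form is stated and proved as Theorem \ref{thm:inv}.

\subsection{The method and earlier work}
For $n=1$ the conjecture fails for an elementary reason. Two disjoint curves which bound a subsurface $F$ cannot both be exact, because $F$ has positive area. Our examples carry this argument to higher dimensions, where Lagrangians no longer separate. We place the Lagrangians in a flat bundle over the surface, so that $F$ lifts to a holomorphic section. In a trivial bundle this curve has index $(n-1)\chi(F)<0$ and disappears under perturbation. We choose instead a monodromy whose derivative is extremal for the relative form of Milnor's inequality \cite{Mil58}, which makes the index zero in every dimension. Theorem \ref{thm:third} then shows that the curve survives any Hamiltonian disjunction. This is impossible once its area is small enough.

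Several ingredients are borrowed. The use of incompressibility and the collar lemma to prevent a conformal structure from degenerating is due to Schoen--Yau \cite{SY79} and Sacks--Uhlenbeck \cite{SU82}, for minimal surfaces. The use of a disjoining isotopy to exclude long strips goes back to Gromov; see Oh \cite{Oh97}. Small non-exact deformations were used by Harris \cite{Har11} to detect exact phenomena that symplectic cohomology misses. The new step in Theorem \ref{thm:third} is a moving boundary condition adapted to the thin part of the hyperbolic metric on the domain.

Moduli spaces of bordered curves of any genus were studied by Liu \cite{Liu02} and, in dimension three, by Ekholm--Shende \cite{ES19}. Lee \cite{Lee03,Lee05} relates torsion to curves of Euler characteristic zero, and Keating \cite{Kea20} uses annuli to distinguish Lagrangians. The closest non-displaceability result that we know of is due to Mak--Smith \cite{MS21}. They use annuli to show that certain disconnected, non-monotone Lagrangians in $S^2\times S^2$ are not displaceable, although each component is.

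\subsection{Some remaining questions}
If $L_0$ and $L_1$ are graded with respect to the same grading, then $\mu(\xi)=0$. For $n\geq4$ all our moduli spaces then have negative dimension. Our method also relies on the fundamental group. We therefore leave the following open.

\begin{qss}
a. Does the conjecture hold for exact Lagrangians with a common grading when $n\geq4$?\\
b. Does it hold for simply connected exact Lagrangians?
\end{qss}

We also do not treat the case $L_0=L_1$ of a narrow monotone Lagrangian, raised in \cite{Cha15}.

\section{Hyperbolic surfaces with boundary}\label{sec:hyp}
\subsection{Collars}\label{sec:collars}
Let $F$ be as in the introduction. A simple closed curve in $F$ is \emph{essential} if it is not contractible; this includes the boundary circles. A simple arc with ends on $\partial F$ is essential if it is not homotopic into $\partial F$ relative to its ends.

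Hyperbolic metrics on $F$ always have geodesic boundary. The Teichm\"uller space $\Tc$ is the space of such metrics modulo diffeomorphisms isotopic to the identity. It is a contractible manifold of dimension $-3\chi(F)$, and we fix a smooth family of representatives $h_t$, $t\in\Tc$, with complex structures $j_t$; see \cite{ES70}.

Given a hyperbolic metric $h$, let $\sys(h)$ be the length of the shortest closed geodesic on the double of $(F,h)$. We use three classical facts. The first two concern closed hyperbolic surfaces \cite[Theorems 4.1.1 and 4.1.6]{Bus92}. The third is Mumford's theorem \cite{Mum71}, applied to the doubles with their involutions.
\begin{itemize}
\item A simple closed geodesic of length $\ell$ has an embedded collar $[-w,w]\times\R/\Z$, where $\sinh w\,\sinh(\ell/2)=1$, on which the metric is
\begin{equation}\label{eq:fermi}
dr^2+\ell^2\cosh^2r\,dy^2.
\end{equation}
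Disjoint simple closed geodesics have disjoint collars.
\item Primitive closed geodesics of length at most $2\operatorname{arcsinh}1$ are simple and pairwise disjoint.
\item If $\sys(h_k)\geq c>0$ for all $k$ then, after passing to a subsequence, there are diffeomorphisms $g_k$ of $F$, preserving the orientation and each boundary circle, such that $g_k^*h_k$ converges smoothly.
\end{itemize}

Fix $0<\ell_0<\operatorname{arcsinh}1$ so small that $w>4$ whenever $\ell\leq2\ell_0$. A \emph{short arc} is a simple geodesic arc $e\subset F$, orthogonal to $\partial F$ at both ends, of length $\ell_e<\ell_0$. Half of the collar of its double contains a rectangle $[-4,4]\times[0,1]\subset F$, with the metric (\ref{eq:fermi}) for $\ell=\ell_e$ and with the sides $y=0,1$ on $\partial F$. These rectangles are pairwise disjoint, and there are at most $3|\chi(F)|$ of them.

\begin{lem}\label{lem:thin}
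If $\sys(h)=\ell\leq\ell_0$, then $F$ contains either a short arc of length $\ell/2$, or a simple closed geodesic of length $\ell$ together with a half-collar $[0,4]\times\R/\Z$.
\end{lem}
\begin{proof}
The shortest geodesic $c$ of the double is equal to its mirror image or disjoint from it. If $c$ does not cross $\partial F$, we may assume that it lies in $F$. It is then a boundary circle or disjoint from the boundary, and in both cases half of its collar lies in $F$. If $c$ crosses $\partial F$, it meets its mirror image, so the involution acts on $c$ as a reflection. Hence $c$ is the double of a short arc.
\end{proof}

\subsection{A function adapted to the thin part}
Fix a smooth even function $\beta\colon\R\to[0,1]$ which is non-increasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix a smooth function $\zeta\colon\R\to[0,1]$ equal to $1$ on $(-\infty,\ell_0/2]$ and to $0$ near $[\ell_0,\infty)$. Define
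$$b_h=\sum_{e\text{ short}}\zeta(\ell_e)\,\beta(r_e)\colon F\to[0,1],$$
where $r_e$ is the coordinate $r$ on the rectangle of $e$, and each term is extended by zero.

The geodesic arc orthogonal to $\partial F$ in a given homotopy class depends smoothly on $h$. Hence so does $b_h$. Moreover $b_{g^*h}=b_h\circ g$ for every diffeomorphism $g$. We write $b_t=b_{h_t}$. By construction,
\begin{equation}\label{eq:var}
\int_{\partial F}|db_h|\leq12|\chi(F)|,
\end{equation}
and on the rectangle of an arc with $\ell_e\leq\ell_0/2$ we have
\begin{equation}\label{eq:plateau}
b_h=1\ \text{ for }0\leq r\leq1,\qquad b_h=0\ \text{ for }2\leq r\leq3.
\end{equation}

\section{Open Gromov-Witten invariants of incompressible classes}\label{sec:gw}
\subsection{Setting}
In this section $(M,\omega)$ is a closed symplectic manifold of dimension $2n$, and $L_0,L_1$ are Lagrangians such that $\omega$ vanishes on $\pi_2(M,L_i)$. Lengths in $M$ refer to a fixed Riemannian metric. Let $\xi$ be the homotopy class of a map $u\colon(F,\partial_0F,\partial_1F)\to(M,L_0,L_1)$. It has an area $\omega(\xi)$, a Maslov index $\mu(\xi)$, and an index
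$$\ind(\xi)=n\chi(F)+\mu(\xi)+\dim\Tc=(n-3)\chi(F)+\mu(\xi).$$

\begin{dfn}\label{dfn:incomp}
The class $\xi$ is \emph{incompressible} if the following hold.
\begin{itemize}
\item[(I1)] No essential simple closed curve is mapped by $u$ to a contractible loop.
\item[(I2)] For $i=0,1$, no essential simple arc with both ends on $\partial_iF$ is mapped to a path which is homotopic into $L_i$ relative to its ends.
\item[(I3)] If a diffeomorphism $g$ preserves the orientation and each boundary circle, and $\xi\circ g=\xi$, then $g$ is isotopic to the identity.
\end{itemize}
\end{dfn}

Suppose there is a map $\rho\colon(M,L_0,L_1)\to(F,\partial_0F,\partial_1F)$ with $\rho\circ u=\mathrm{id}$. Then $\xi$ is incompressible. Indeed (I1) and (I2) are clear, and (I3) holds because homotopic orientation preserving diffeomorphisms of $F$ are isotopic \cite[\S 1.4]{FM12}.

\begin{dfn}
Let $\Sigma(\xi)$ be the set of components of $\Pc(L_0,L_1)$ which contain a path $u\circ e$, where $e$ is a simple arc from $\partial_0F$ to $\partial_1F$. The pair $(L_0,L_1)$ is \emph{$\xi$-separated} if none of these components contains a constant path.
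\end{dfn}

In particular, disjoint Lagrangians are $\xi$-separated.

\subsection{Moving boundary conditions}
Let $\phi_a$, $a\in[0,1]$, be a symplectic isotopy with $\phi_0=\mathrm{id}$, and put $L^a=\phi_a(L_1)$. We identify $\Pc(L_0,L_1)$ with $\Pc(L_0,L^a)$ by sending a path $c$ to $y\mapsto\phi_{ay}(c(y))$.

Given a smooth function $\kappa\colon\partial_1F\to[0,1]$, we say that $u\colon F\to M$ has \emph{boundary condition $\kappa$} if
$$u(\partial_0F)\subset L_0,\qquad u(z)\in L^{\kappa(z)}\ \text{ for }z\in\partial_1F.$$
Extend $\kappa$ to $\tilde\kappa\colon F\to[0,1]$, vanishing on $\partial_0F$. Then $v(z)=\phi_{\tilde\kappa(z)}^{-1}(u(z))$ has boundary on $L_0$ and $L_1$. Its homotopy class does not depend on the extension, and we call it the class of $u$. Taking $\kappa\equiv a$, we regard $\xi$ as a class for each pair $(L_0,L^a)$. This preserves incompressibility, the index and the set $\Sigma(\xi)$. We call $a$ \emph{separated} if $(L_0,L^a)$ is $\xi$-separated.

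\begin{lem}\label{lem:area}
Suppose that $\phi_a$ is generated by a Hamiltonian $H_a$. If $u$ has boundary condition $\kappa$ and class $\xi$, then
$$\Big|\int_Fu^*\omega-\omega(\xi)\Big|\leq\max|H|\int_{\partial_1F}|d\kappa|.$$
\end{lem}
\begin{proof}
The pull-back of $\omega$ by $(a,x)\mapsto\phi_a(x)$ is $\omega\pm d\big((H_a\circ\phi_a)\,da\big)$. Pull this back by $(\tilde\kappa,v)$ and apply Stokes' theorem.
\end{proof}

From now on $\xi$ is incompressible.

\begin{lem}\label{lem:short}
The set of separated values is open in $[0,1]$. For each compact set $I$ of separated values there is $\delta>0$ with the following property. Let $u$ have class $\xi$ and any boundary condition $\kappa$. Let $c$ be an essential simple closed curve, or an essential simple arc such that $\kappa$ takes one and the same value in $I$ at those ends of $c$ which lie on $\partial_1F$. Then $u\circ c$ has length at least $\delta$.
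\end{lem}
\begin{proof}
Short loops in $M$ are contractible. Short paths with both ends on $L_0$, or with both ends on $L^a$, are homotopic into that Lagrangian, uniformly in $a$. So (I1) and (I2) give the bound for closed curves and for arcs with both ends on the same boundary circle.

Next, let $a_k\to a$, and let $c_k\in\Pc(L_0,L^{a_k})$ be paths whose lengths tend to zero and whose components belong to $\Sigma(\xi)$. A subsequence converges to the constant path at a point $x\in L_0\cap L^a$. The path space is locally path connected, so for large $k$ our identifications match the component of $c_k$ with that of $x$. Hence $a$ is not separated. Taking $a_k\in I$ gives the bound for the remaining arcs. Taking constant paths $c_k$ shows that the non-separated values form a closed set.
\end{proof}

\subsection{Compactness}
A \emph{datum} is a smooth family $\Jb=\{J_{t,z}\}$ of $\omega$-compatible almost complex structures, indexed by $(t,z)\in\Tc\times F$, which is constant for $t$ outside a compact subset of $\Tc$. For a path of data $\Jb^s$, $s\in[0,1]$, we require one compact subset to work for all $s$.

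For $(a,a')\in[0,1]^2$, let $\Mc(a,a';\Jb)$ be the set of pairs $(t,u)$, where $t\in\Tc$ and $u\colon F\to M$ is a solution of
$$du(z)\circ j_t=J_{t,z}\circ du(z)$$
with class $\xi$ and with boundary condition
\begin{equation}\label{eq:kappa}
\kappa=a\,b_t+a'(1-b_t).
\end{equation}
For $a=a'$ this is the usual moduli space of curves with boundary on $L_0$ and $L^a$.

\begin{prop}\label{prop:compact}
Let $I$ be a compact set of separated values and $\Jb^s$ a path of data. Let $(t_k,u_k)\in\Mc(a_k,a'_k;\Jb^{s_k})$ be a sequence of bounded area such that, for each $k$, at least one of $a_k,a'_k$ lies in $I$. Then a subsequence of $(t_k,u_k)$ converges in $\Tc\times C^\infty(F,M)$.
\end{prop}
\begin{proof}
We may assume that $a_k$, $a'_k$ and $s_k$ converge. The almost complex structures involved form a compact family, so the area bound gives a bound $\int_F|du_k|^2\leq E$.

\smallskip\noindent\textit{Step 1: $\sys(h_{t_k})$ is bounded away from zero.}\\
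Suppose that $\sys(h_{t_k})\leq\ell_0$, and apply Lemma \ref{lem:thin}. In the case of a closed geodesic, let $U$ be the part $0\leq r\leq1$ of its half-collar. In the case of an arc, (\ref{eq:plateau}) shows that $\kappa=a_k$ on the part $0\leq r\leq1$ of its rectangle, and that $\kappa=a'_k$ on the part $2\leq r\leq3$. Let $U$ be one of these two parts on which the value of $\kappa$ lies in $I$.

In both cases, Lemma \ref{lem:short} applies to every curve $\{r=\text{const}\}$ in $U$. Let $\ell\leq\sys(h_{t_k})$ be the length of the geodesic or arc. By (\ref{eq:fermi}) and the Cauchy--Schwarz inequality,
$$E\geq\int_U\frac{|\partial_yu_k|^2}{\ell\cosh r}\,dy\,dr\geq\frac{\delta^2}{\ell\cosh3}.$$
This bounds $\ell$, and hence $\sys(h_{t_k})$, from below.

\smallskip\noindent\textit{Step 2: Convergence after reparametrization.}\\
After passing to a subsequence, either $t_k$ converges or it leaves every compact set. In the first case put $g_k=\mathrm{id}$. In the second, Step 1 and Mumford's theorem give diffeomorphisms $g_k$ such that $g_k^*h_{t_k}$ converges. In this case the almost complex structure does not depend on $(t,z)$ for large $k$.

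In both cases the maps $u_k\circ g_k$ solve a smoothly convergent sequence of Cauchy--Riemann equations on $F$. Their boundary conditions also converge smoothly, since $b_{t_k}\circ g_k=b_{g_k^*h_{t_k}}$. By Gromov compactness on a fixed domain \cite[Chapter 4]{MS04}, \cite[\S 8]{Sei08}, a subsequence converges smoothly unless a bubble forms. A bubble would be a non-constant holomorphic sphere, or a non-constant holomorphic disc with boundary on $L_0$ or on a single $L^a$. These are excluded by the assumption on $\pi_2(M,L_i)$.

\smallskip\noindent\textit{Step 3: The reparametrization is not needed.}\\
By Step 2, the classes $\xi\circ g_k$ agree for all large $k$. By (I3), these $g_k$ are all isotopic to a single diffeomorphism $g$. So $t_k$ is represented by the convergent sequence of metrics $g_*(g_k^*h_{t_k})$. Hence the second case of Step 2 does not occur.
\end{proof}

\subsection{Invariance}
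The following contains Theorem \ref{thm:third}.

\begin{thm}\label{thm:inv}
Let $\xi$ be incompressible with $\ind(\xi)=0$, and let $(L_0,L_1)$ be $\xi$-separated. Then there are data $\Jb$ for which $\Mc(0,0;\Jb)$ is regular. For any such datum it is a finite set, and
$$GW(L_0,L_1;\xi)=\#\Mc(0,0;\Jb)\in\Z/2$$
does not depend on $\Jb$. If $\phi_a$ is a Hamiltonian isotopy and $(L_0,\phi_1(L_1))$ is also $\xi$-separated, then $GW(L_0,\phi_1(L_1);\xi)=GW(L_0,L_1;\xi)$.
\end{thm}
\begin{proof}
For any datum, $\Mc(0,0;\Jb)$ is the zero set of a Fredholm section of index $\ind(\xi)=0$, and it is compact by Proposition \ref{prop:compact}. Choose a relatively compact open set $V\subset\Tc$ containing its projection to $\Tc$. We perturb $J_{t,z}$ for $t\in V$ only, which creates no solutions with $t\notin V$. By (I1) every solution is non-constant, so $du\neq0$ on an open subset of the interior of $F$. Since the perturbations may depend on $z$, the universal linearized operator is onto, by the argument of \cite[\S 3.2]{MS04}; no injectivity of $u$ is needed. The Sard--Smale theorem gives regular data, and a regular moduli space is finite.

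Now let $\Jb^0$ and $\Jb^1$ be regular for $(L_0,L^0)$ and $(L_0,L^1)$ respectively, and join them by a path of data. Let $s\mapsto(a(s),a'(s))$ be a smooth parametrization of the broken line
$$(0,0)\longrightarrow(1,0)\longrightarrow(1,1),$$
and set
$$\mathcal W=\{(s,t,u)\mid(t,u)\in\Mc(a(s),a'(s);\Jb^s)\}.$$
By Lemma \ref{lem:area} and (\ref{eq:var}), areas in $\mathcal W$ are at most $\omega(\xi)+12|\chi(F)|\max|H|$. On the first segment $a'=0$, and on the second $a=1$. So Proposition \ref{prop:compact} applies with $I=\{0,1\}$, and $\mathcal W$ is compact for every path of data. After perturbing the path for $0<s<1$ as above, $\mathcal W$ is a compact one-manifold with boundary $\Mc(0,0;\Jb^0)\sqcup\Mc(1,1;\Jb^1)$. This proves the last claim. The constant isotopy gives independence of $\Jb$.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $\xi$ be incompressible with $\ind(\xi)=0$ and $\omega(\xi)=0$, and let $(L_0,L_1)$ be $\xi$-separated. Let $\psi_a$ be any symplectic isotopy with $\psi_0=\mathrm{id}$. For all small $\eps>0$, the pair $(L_0,\psi_\eps(L_1))$ is $\xi$-separated and $GW(L_0,\psi_\eps(L_1);\xi)=0$.
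\end{cor}
\begin{proof}
The first claim is part of Lemma \ref{lem:short}. Fix a datum $\Jb$, and suppose that $\Mc(\eps_k,\eps_k;\Jb)$ is non-empty for a sequence $\eps_k\to0$. The areas of these solutions tend to $\omega(\xi)=0$. By Proposition \ref{prop:compact}, a subsequence converges to a constant map in the class $\xi$, contrary to (I1).
\end{proof}

\section{A flat bundle with a rigid section of genus one}\label{sec:bundle}
\subsection{The fibre}\label{sec:fibre}
Take the unit disc in $\C$, with centre $p$, and twelve equal small boundary intervals centred at the twelfth roots of unity. Join opposite intervals by six bands, so as to obtain an oriented surface $\Phi$. It has genus three and connected boundary.

Each band gives a simple closed curve, made of its core and a diameter. We number these curves $W_k$, $k\in\Z/6$, so that the tangent line to $W_k$ at $p$ is
$$T_k=e^{-\sqrt{-1}\,\pi k/6}\,\R.$$
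The $W_k$ form a basis of $H_1(\Phi;\Z)$. Any two of them meet only at $p$, transversely. Give the disc the radial Liouville form and regard the bands as Weinstein handles. This yields a Liouville form $\lambda_\Phi$ which vanishes on every $W_k$.

The rotation by $-\pi/6$ extends to a diffeomorphism $R$ of $\Phi$ with $R(W_k)=W_{k+1}$. We isotope it in a collar so that it is the identity near $\partial\Phi$. A neighbourhood of $W_i\cup W_{i+1}$ is a torus with one hole. Its quarter turn, undone near the boundary of the neighbourhood, is a diffeomorphism $Q_i$ of $\Phi$ which exchanges $W_i$ and $W_{i+1}$. Thus $g_i=R^3Q_i$ satisfies
\begin{equation}\label{eq:g}
g_i(W_i)=W_{i+4},\qquad g_i(W_{i+1})=W_{i+3},\qquad g_i(p)=p\qquad(i=1,2,3).
\end{equation}

\begin{lem}\label{lem:moser}
Let $(\Phi,\lambda)$ be a Liouville surface, and let $W,W'$ be simple closed curves in its interior meeting transversely in one point. Let $g$ be a diffeomorphism equal to the identity near $\partial\Phi$, and suppose that $\lambda$ has zero integral over $W$, $W'$, $g(W)$ and $g(W')$. Then $g$ is isotopic to a diffeomorphism $g'$, equal to the identity near $\partial\Phi$, such that $g'^*\lambda-\lambda$ is exact, $g'(W)=g(W)$ and $g'(W')=g(W')$.
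\end{lem}
\begin{proof}
Put $\lambda_\tau=(1-\tau)\lambda+\tau g^*\lambda$. Each $d\lambda_\tau$ is an area form. The vector field defined by $\iota_{Y_\tau}d\lambda_\tau=\lambda-g^*\lambda$ vanishes near $\partial\Phi$, and its flow $f_\tau$ makes $f_\tau^*\lambda_\tau-\lambda$ exact. So $\lambda$ has zero integral over $f_\tau^{-1}(W)$ and $f_\tau^{-1}(W')$.

These two isotopies of curves are therefore generated by functions on the curves. Normalize the functions to vanish at the crossing point, and extend them to one Hamiltonian supported in the interior. Its flow $\eta_\tau$ carries $W$ and $W'$ to $f_\tau^{-1}(W)$ and $f_\tau^{-1}(W')$. Take $g'=g\circ f_1\circ\eta_1$.
\end{proof}

From now on the $g_i$ are exact symplectomorphisms which satisfy (\ref{eq:g}) and are the identity near $\partial\Phi$. Let $\overline\Phi$ be the closed surface obtained by capping $\Phi$ with a disc. We extend the area form to it, and extend the $g_i$ by the identity.

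\subsection{The bundle and its Lagrangians}\label{sec:lags}
Let $\Delta$ be a disc whose boundary is divided, counterclockwise, into twelve arcs $A_1,C_1,A_2,C_2,\dots,A_6,C_6$. Glue $C_i$ to $C_{i+3}$, reversing the direction, for $i=1,2,3$. The result is an oriented surface $F$ with $\chi(F)=-2$. On its boundary, $A_k$ is followed by $A_{k+4}$. So there are two boundary circles,
$$\partial_0F=A_1\cup A_5\cup A_3,\qquad\partial_1F=A_2\cup A_6\cup A_4,$$
and $F$ has genus one.

Form a flat $\overline\Phi$-bundle over $F$ from $\Delta\times\overline\Phi$, using $g_i$ to glue the fibres over $C_i$ to those over $C_{i+3}$. By (\ref{eq:g}), the sets $A_k\times W_k$ fit together into a flat circle bundle over $\partial F$, and $p$ defines a flat section. The normal bundle $N$ of this section is a flat symplectic plane bundle. The lines $T_k$ form a parallel subbundle $T\subset N|_{\partial F}$.

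\begin{lem}\label{lem:maslov}
The Maslov index of $(N,T)$ is $2=-\chi(F)$.
\end{lem}
\begin{proof}
Extend $T$ to a line field along the three arcs $C_i\subset F$. This gives a loop of lines along $\partial\Delta$. In a trivialization of $N$ over $F$, the contributions of $C_i$ and $C_{i+3}$ to its rotation cancel. So the total rotation of the loop is $\pi\mu(N,T)$. We may compute it in any trivialization over $\Delta$, and we use the flat one.

Along $A_k$ the line is constant. Along $C_i$, $i=1,2,3$, choose the line to turn clockwise from $T_i$ to $T_{i+1}$, through the angle $\pi/6$. The map $dg_i$ preserves orientation, so it sends this path to an embedded clockwise path from $T_{i+4}$ to $T_{i+3}$. The gluing reverses the direction. Hence along $C_{i+3}$ the line turns counterclockwise from $T_{i+3}$ to $T_{i+4}$, through the angle $5\pi/6$. The total rotation is $3(5\pi/6-\pi/6)=2\pi$.
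\end{proof}

Since this index is even, $T$ is orientable over both boundary circles or over neither. Replacing $Q_1$ by $Q_1^{-1}$ exchanges the two cases, because $Q_1^2$ reverses both $W_1$ and $W_2$. We make the choice for which $T$ is orientable. The holonomy of the circle bundle around each $\partial_iF$ then preserves orientation.

Let $S\supset F$ be the double of $F$, a closed surface of genus three, and let $\varrho\colon S\to F$ be the folding map. Pulling back by $\varrho$ extends our flat bundle over $S$. Put $m=n-1$, and let
$$\pi\colon M\to S$$
be the fibre product of $m$ copies of this bundle. It is a flat bundle with fibre $\overline\Phi^m$ and a flat section $\pb=(p,\dots,p)$. The product area form on the fibres defines a closed two-form $\omega_v$ on $M$, whose kernel is the horizontal distribution. For any area form $\omega_S$ on $S$ inducing the orientation of $F$, the form
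$$\omega=\pi^*\omega_S+\omega_v$$
is symplectic.

The sets $A_k\times W_k^m$ form two Lagrangians, $L_0$ over $\partial_0F$ and $K(\partial_1F)$ over $\partial_1F$. They are tori, by our choice of $Q_1$. If a curve $\gamma$ is obtained from $\partial_1F$ by an isotopy of $S$, then the horizontal lift of the isotopy carries $K(\partial_1F)$ to a Lagrangian torus $K(\gamma)$ over $\gamma$. Note that $\omega_v$ vanishes on all these tori.

The base and fibre of $M$ are aspherical, and the curves $\partial_iF\subset S$ and $W_k\subset\overline\Phi$ are not contractible. So $M$ is aspherical and the tori are $\pi_1$-injective. In particular their relative second homotopy groups vanish.

Let $\xi$ be the class of $\pb|_F\colon(F,\partial_0F,\partial_1F)\to(M,L_0,K(\partial_1F))$, which we transport along isotopies. It is incompressible, since $\varrho\circ\pi$ is a left inverse. By Lemma \ref{lem:maslov},
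\begin{equation}\label{eq:mu}
\mu(\xi)=2\chi(F)+2m=2(n-3),\qquad\ind(\xi)=0.
\end{equation}

\subsection{The invariant}
Call a compatible almost complex structure $J$ on $M$ \emph{split} if it preserves the horizontal and vertical distributions and makes $\pi$ holomorphic for a complex structure $j_S$ on $S$. If $u$ is $J$-holomorphic, then $u^*\omega_v\geq0$ pointwise, with equality exactly where $du$ is horizontal.

\begin{prop}\label{prop:count}
Let $\gamma$ be obtained from $\partial_1F$ by an isotopy in $F\setminus\partial_0F$. Then, for every area form $\omega_S$, we have $GW(L_0,K(\gamma);\xi)=1$.
\end{prop}
\begin{proof}
After changing $\omega_S$ by a diffeomorphism, we may assume that $\gamma=\partial_1F$. Take a constant datum given by a split $J$, with $j_S|_F=j_{t_0}$ for some $t_0\in\Tc$. Then $(t_0,\pb|_F)$ is a solution.

\smallskip\noindent\textit{Step 1: It is the only solution.}\\
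Let $(t,u)$ be a solution. The integral of $u^*\omega_v$ depends only on $\xi$, so it is zero. Hence $u$ is horizontal.

The holomorphic map $f=\pi\circ u$ has degree one over the interior of $F$ and degree zero over $S\setminus F$. So it is a biholomorphism $(F,j_t)\to(F,j_{t_0})$. It is homotopic to the identity of $F$, as one sees by composing a homotopy in $S$ with $\varrho$. Therefore $t=t_0$. Also $f=\mathrm{id}$, since an isometry of $F$ homotopic to the identity is trivial.

Thus $u$ is a flat section. Over $\Delta$ it is a constant point of $\overline\Phi^m$, which lies in every $W_k^m$. So $u=\pb|_F$.

\smallskip\noindent\textit{Step 2: It is regular.}\\
In a flat trivialization write $u=(f,w)$. The equations are
$$df\circ j_t=j_S\circ df,\qquad dw\circ j_t=J(f,w)\circ dw.$$
At our solution $dw=0$, so the linearization is the direct sum of two operators. The first acts on $T_{t_0}\Tc$ and on vector fields on $F$ tangent to the boundary. It is an isomorphism, because there are no non-zero holomorphic vector fields of this kind and $T_{t_0}\Tc$ is the cokernel of $\bar\partial$ on $(TF,T\partial F)$.

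The second operator is $\nu\mapsto(\nabla\nu)^{0,1}$ on sections of $(N^{\oplus m},T^{\oplus m})$, where $\nabla$ is the flat connection. Its index is $m(\chi(F)+2)=0$. If $\nu$ is in its kernel, then flatness and Stokes' theorem give
$$\int_F|\nabla\nu|^2=\int_{\partial F}\omega_v(\nu,\nabla\nu).$$
The right-hand side vanishes, since $T^{\oplus m}$ is parallel and Lagrangian. So $\nu$ is constant over $\Delta$, with value in $T_1^{\oplus m}\cap T_2^{\oplus m}=0$. Hence the second operator is an isomorphism too.
\end{proof}

\section{The examples and proofs of Theorems \ref{thm:first} and \ref{thm:second}}\label{sec:ex}
\subsection{The pair and its Floer complex}\label{sec:pair}
The arc $C_1\subset F$ joins $\partial_1F$ to $\alpha=\partial_0F$. Push a finger of $\partial_1F$ along this arc and slightly across $\alpha$. We obtain a curve $\gamma$ which meets $\alpha$ transversely in two points. The tip of the finger is a bigon $B$, lying outside the interior of $F$. Let $F'$ be the part of $F$ not swept by the finger. We choose $\omega_S$ so that
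\begin{equation}\label{eq:balance}
\int_B\omega_S=\int_{F'}\omega_S,
\end{equation}
and we set $L_1=K(\gamma)$. For the pair $(L_0,L_1)$, condition (\ref{eq:balance}) says that $\omega(\xi)=0$. Undoing the finger move proves Theorem \ref{thm:first}(c).

In the flat trivialization near $C_1$ and $B$, the fibres of $L_0$ and $L_1$ are $W_1^m$ and $W_2^m$. So $L_0\cap L_1$ consists of two transverse points $x,y$, the values of $\pb$ at the corners of $B$. They are joined by the strip $\pb(B)$, and we name them so that it runs from $x$ to $y$.

\begin{lem}\label{lem:loops}
The two boundary loops of any loop in $\Pc(L_0,L_1)$ are homotopic, in $L_0$ and $L_1$ respectively, to loops in fibres. The component of $\Pc(L_0,L_1)$ containing $x$ and $y$ is simply connected.
\end{lem}
\begin{proof}
The boundary loops project to freely homotopic powers of $\alpha$ and $\gamma$. These two simple curves are not isotopic in $S$, since $\partial F$ does not bound an annulus. So both powers are trivial.

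Since $\pi_2(M)=0$ and the $L_i$ are $\pi_1$-injective, the fundamental group of the path space at $x$ is $\pi_1(L_0,x)\cap\pi_1(L_1,x)\subset\pi_1(M,x)$. By the first claim this is $\pi_1(W_1^m)\cap\pi_1(W_2^m)\subset\pi_1(\overline\Phi^m)$. It is trivial because $W_1$ and $W_2$ are independent in homology.
\end{proof}

\begin{lem}\label{lem:strip}
For a split $J$ there is exactly one non-constant Floer strip in $M$, up to translation. It runs from $x$ to $y$ and is regular of index one.
\end{lem}
\begin{proof}
By Lemma \ref{lem:loops}, the homotopy class of a strip is determined by its ends. So only strips from $x$ to $y$ have positive area, and these are homotopic to $\pb(B)$. As in Proposition \ref{prop:count}, such a holomorphic strip is horizontal and projects biholomorphically onto $B$. It is therefore $\pb(B)$.

The linearization is again a direct sum. The base part is that of an embedded bigon in a surface, which is regular of index one \cite[\S 13]{Sei08}. The vertical part has constant transverse boundary conditions. So its index is zero, and its kernel vanishes by the same application of Stokes' theorem.
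\end{proof}

With only two intersection points, strips from $x$ to $y$ cannot break, and there are no bubbles. So their signed count is $\pm1$ for every regular almost complex structure. This proves Theorem \ref{thm:first}(b) in $M$.

\subsection{Non-displaceability}
\begin{prop}\label{prop:nondisp}
For every Hamiltonian isotopy $\phi_s$ of $M$, the pair $(L_0,\phi_1(L_1))$ is not $\xi$-separated. In particular $L_0\cap\phi_1(L_1)\neq\emptyset$.
\end{prop}
\begin{proof}
The curve $\partial_1F$ does not separate $S$. So there is a symplectic flow on $S$ with unit flux across it, in the direction pointing out of $F$. We write $\psi_a$ both for this flow and for its horizontal lift, which is a symplectic flow on $M$. Applying $\psi_a$ to the second Lagrangian increases $\omega(\xi)$ by $a$.

Suppose that $(L_0,\phi_1(L_1))$ is $\xi$-separated. For this pair $\omega(\xi)=0$, by Lemma \ref{lem:area}. By Corollary \ref{cor:vanish}, we can fix $0<\eps<\int_F\omega_S$ such that $(L_0,\psi_\eps\phi_1(L_1))$ is $\xi$-separated and
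\begin{equation}\label{eq:zero}
GW(L_0,\psi_\eps\phi_1(L_1);\xi)=0.
\end{equation}

There is a graph in $F$, containing $\alpha$, whose complement is a collar of $\partial_1F$. Push $\partial_1F$ across this collar to a curve $\gamma_\eps$ which, together with $\alpha$, bounds a subsurface of $F$ of area $\eps$. By Proposition \ref{prop:count},
\begin{equation}\label{eq:one}
GW(L_0,K(\gamma_\eps);\xi)=1.
\end{equation}

Let $\gamma^\tau$, $\tau\in[0,1]$, be the isotopy from $\gamma_\eps$ back to $\partial_1F$, followed by the finger move. Let $E(\tau)$ be the area of $\xi$ for the pair $(L_0,K(\gamma^\tau))$, so that $E(0)=\eps$ and $E(1)=0$. The isotopy $\psi_{\eps-E(\tau)}(\gamma^\tau)$ has zero flux at all times, so it is induced by a Hamiltonian on $S$. The pull-back of this Hamiltonian to $M$ generates the horizontal lift, which carries $K(\gamma_\eps)$ to $\psi_\eps(L_1)$. Follow it by the Hamiltonian isotopy $\psi_\eps\phi_s\psi_\eps^{-1}$. We obtain a Hamiltonian isotopy from $K(\gamma_\eps)$ to $\psi_\eps\phi_1(L_1)$.

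Let $K^\tau$ be the concatenation of the paths $K(\gamma^\tau)$ and $\phi_s(L_1)$. All the isotopies along which we transported $\xi$ are paths in the two-parameter family $\psi_a(K^\tau)$, whose parameter space is contractible. So our Hamiltonian isotopy matches the classes $\xi$ in (\ref{eq:zero}) and (\ref{eq:one}). This contradicts Theorem \ref{thm:inv}.
\end{proof}

This proves all the claims of Theorem \ref{thm:first} concerning $M$.

\subsection{The Liouville domain}\label{sec:liouville}
Let $S_0\subset S$ be obtained by adding collars to $F$, so that its interior contains $F\cup B$. Choose a primitive $\lambda_S$ of $\omega_S$ on $S_0$ with $\int_\alpha\lambda_S=0$. This is possible since $\alpha$ is homologically non-trivial. By (\ref{eq:balance}), $\int_\gamma\lambda_S=0$ as well. Each component of $\partial S_0$ bounds an annulus together with $\alpha$ or $\gamma$, so $\lambda_S$ has positive integral over it. After adding an exact form, $\lambda_S$ is positive along $\partial S_0$, and is thus a Liouville form.

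Consider the flat $\Phi$-bundle over $S_0$. Flat trivializations over the sets $U_i$ of an open cover give local forms $\lambda_i$, pulled back from $\lambda_\Phi$. Since the monodromy is exact, $\lambda_i-\lambda_j=dk_{ij}$ for unique functions $k_{ij}$ vanishing near the boundary of the fibres. By uniqueness they form a cocycle. If $\{\rho_j\}$ is a partition of unity on $S_0$, the forms $\lambda_i-d\big(\sum_j\rho_jk_{ij}\big)$ therefore agree on overlaps.

Let $X'\subset M$ be the subbundle over $S_0$ with fibre $\Phi^m$. Summing the form just constructed over the $m$ factors gives a primitive $\lambda_v$ of $\omega_v$ on $X'$. The form $\pb^*\lambda_v$ is closed, because $\pb$ is flat. Hence
$$\lambda=\lambda_v+\pi^*(\lambda_S-\pb^*\lambda_v)$$
is a primitive of $\omega$.

The group $H_1(L_i)$ is generated by the circles $W_k$ in the $m$ factors of a fibre, together with $\pb(\alpha)$ or $\pb(\gamma)$. The form $\lambda$ has zero integral over all of these. So $L_0$ and $L_1$ are exact.

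Split the Liouville vector field $Z$ of $\lambda$ into its vertical and horizontal parts. Consider a face of $X'$ on which one fibre coordinate lies in $\partial\Phi$. There the horizontal part is tangent to the face and the vertical part points outwards. Over $\partial S_0$ the vertical part is tangent. Multiply $\omega_S$ and $\lambda_S$ by a constant $c>0$, which preserves (\ref{eq:balance}). As $c\to\infty$, the projection $d\pi(Z)$ converges uniformly to the Liouville vector field of $S_0$. So for large $c$, the field $Z$ points outwards along every face.

Rounding the corners of $X'$ gives a Liouville domain $X\subset M$. Its interior contains $L_0$, $L_1$, the strip $\pb(B)$ and the isotopy of (c). The arguments of \S\ref{sec:lags} and Lemma \ref{lem:loops} apply to $X$. Thus $X$ is aspherical, $\pi_2(X,L_i)=0$, and the component of $x$ and $y$ in the path space of $X$ is simply connected.

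\begin{proof}[Proof of Theorem \ref{thm:first}]
It remains to prove (b) and (d) in $\widehat X$, and the claims on Maslov indices.

\smallskip\noindent\textit{Step 1: The Floer complex in $\widehat X$.}\\
Take a generic almost complex structure on $X$ of contact type near $\partial X$, and extend it both to $\widehat X$ and to $M$. Let $u$ be a strip from $x$ to $y$ in either manifold. Its area equals that of $\pb(B)$, which is the difference of actions computed from $\lambda$. Let $\Omega$ be the part of the domain mapped outside $X$, after moving $\partial X$ slightly inwards to make it transverse to $u$. Stokes' theorem on the complement of $\Omega$ gives $\int_\Omega u^*\omega=\int_{\partial\Omega}u^*\lambda$. This is non-positive by the contact type condition, as in \cite[Lemma 7.2]{AS10}. So $u$ stays in $X$. The strips in $\widehat X$ and in $M$ therefore coincide, and (b) follows from \S\ref{sec:pair}.

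\smallskip\noindent\textit{Step 2: Hamiltonian isotopies of $\widehat X$.}\\
Let $\phi_s$ be such an isotopy, and let $Z^\tau$ be the Liouville flow. Choose $\tau_0$ so large that $Z^{-\tau_0}\phi_s(L_1)$ lies in the interior of $X$ for all $s\in[0,1]$. Consider the path $Z^{-\tau}(L_0)$, $0\leq\tau\leq\tau_0$, and the path $Z^{-\tau}(L_1)$ followed by $Z^{-\tau_0}\phi_s(L_1)$. Both consist of exact Lagrangians in the interior of $X$. So they are induced by Hamiltonian isotopies supported there, with time-one maps $f_0$ and $f_1$. Then $f_0^{-1}f_1$ extends to a Hamiltonian diffeomorphism of $M$, and
\begin{equation}\label{eq:shrink}
\big(L_0,\ f_0^{-1}f_1(L_1)\big)=f_0^{-1}Z^{-\tau_0}\big(L_0,\ \phi_1(L_1)\big).
\end{equation}
Now (d) follows from Proposition \ref{prop:nondisp}.

\smallskip\noindent\textit{Step 3: Gradings.}\\
The $W_k$ form a basis of $H_1(\Phi;\Z)$. So there is a unique homotopy class of line fields on $\Phi$ for which all of them have Maslov index zero. By uniqueness, $R$ preserves this class. So does the Dehn twist along each $W_k$, since that curve has Maslov index zero. Each $Q_i$ is isotopic to a product of twists along $W_i$ and $W_{i+1}$, which generate the mapping class group of their neighbourhood \cite[\S 3.6]{FM12}. Hence the monodromy preserves the class.

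As $S_0$ retracts onto a graph, the $\Phi$-bundle over $S_0$ carries a vertical line field which is in this class on each fibre. Together with a line field on $S_0$, it defines a Lagrangian subbundle of $TX$, and so a grading of $X$. The Maslov classes of $L_0$ and $L_1$ vanish on loops in the fibres. By Lemma \ref{lem:loops}, the Maslov index then vanishes on all loops in the path space.

Let $\mu_i$ be the value of the Maslov class of $L_i$ on the loop $\xi(\partial_iF)$. By (\ref{eq:mu}), we have $\mu_0+\mu_1=2(n-3)$. Changing the line field on $S_0$ adds $(d,-d)$ to $(\mu_0,\mu_1)$, where $d$ is any integer. So each $L_i$ is graded for some grading of $X$, and the Maslov index vanishes on $H_2(X,L_i)$. If $n=3$, we can arrange $\mu_0=\mu_1=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:second}}
Fix a prime $q\geq5$. We pass to a $q$-fold cover in which the tori remain connected and $\xi$ has $q$ independent lifts.

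\smallskip\noindent\textit{Step 1: An invariant cohomology class on the fibre.}\\
Enlarge $\Phi$ by a boundary connected sum with a one-holed torus $Y$. Extend the Liouville form, and extend the $g_i$ by the identity. Since $T$ is orientable, we can orient the $W_k$ so that (\ref{eq:g}) holds for oriented curves. Choose $\theta\colon H_1(\Phi;\Z)\to\Z/q$ with
$$\theta(W_k)=1\ \text{ for $k$ odd},\qquad\theta(W_k)=2\ \text{ for $k$ even},\qquad\theta|_{H_1(Y)}\neq0.$$
Write $H_1(\Phi;\Z)=\langle W_i,W_{i+1}\rangle\oplus P_i$, an orthogonal sum for the intersection form. The maps $\theta$ and $\theta\circ g_i$ agree on the first summand. Both are non-zero on $P_i$, which contains $H_1(Y)$.

The lattice $P_i$ is the homology of a genus three subsurface with one boundary circle, disjoint from $W_i\cup W_{i+1}$. The mapping class group of this subsurface surjects onto $Sp(6,\Z/q)$ \cite[Chapter 6]{FM12}, which acts transitively on non-zero covectors. So after precomposing $g_i$ with a diffeomorphism supported in the subsurface, we have $\theta\circ g_i=\theta$. Lemma \ref{lem:moser} makes $g_i$ an exact symplectomorphism again.

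All the preceding arguments, except the one on gradings, apply to this fibre and monodromy. They give $X\subset M$, $L_0$, $L_1$ and $\xi$ as before.

\smallskip\noindent\textit{Step 2: The cover.}\\
The section $\pb$ splits $\pi_1(M)$ as $\pi_1(\overline\Phi^m)\rtimes\pi_1(S)$. Since $\theta$ is invariant, applying it to the first factor of the fibre defines a homomorphism $\Theta\colon\pi_1(M)\to\Z/q$ which vanishes on $\pi_1(S)$. Let $\widetilde M\supset\widetilde X$ be the corresponding covers.

The preimage $\widetilde L_i$ of $L_i$ is a connected torus, because $\Theta$ is non-zero on $\pi_1(L_i)$. The path space of $(\widetilde L_0,\widetilde L_1)$ is a $q$-fold cover of that of $(L_0,L_1)$, and the simply connected component of $x$ and $y$ has $q$ lifts. So the Floer complex is as stated in the theorem.

The map $\pb|_F$ has $q$ lifts. Their classes $\xi_1,\dots,\xi_q$ are incompressible, of index zero.

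\smallskip\noindent\textit{Step 3: The sets $\Sigma(\xi_j)$ are pairwise disjoint.}\\
We may check this with $K(\partial_1F)$ in place of $L_1$. Let $e$ be a simple arc from $\partial_0F$ to $\partial_1F$, and consider a loop in the path space based at $\pb\circ e$. By Lemma \ref{lem:loops}, we may assume that its boundary loops lie in fibres. They become homotopic after parallel transport along $e$.

In the first factor, this gives a relation $k[W]=k'[W']$ in $H_1(\overline\Phi;\Z)$, where $W,W'$ are non-separating simple curves with $\theta(W)=1$ and $\theta(W')=2$. Both classes are primitive, and $[W]\neq\pm[W']$ because $q\geq5$. Hence $k=0$, and $\Theta$ vanishes on the loop. Therefore the $q$ lifts of $\pb\circ e$ lie in different components of $\Pc(\widetilde L_0,\widetilde L_1)$.

Now suppose that $\xi_j\circ e$ and $\xi_l\circ e'$ lie in the same component. Projecting to $F$ by $\varrho\circ\pi$ shows that $e$ and $e'$ are homotopic through paths from $\partial_0F$ to $\partial_1F$. So $\xi_j\circ e$ and $\xi_l\circ e$ lie in the same component, and $j=l$.

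\smallskip\noindent\textit{Step 4: Counting intersection points.}\\
By Step 3, the classes $\xi_j$ are distinct. So each contains exactly one lift of the curve of Proposition \ref{prop:count}, and that proposition holds for $(\widetilde M,\xi_j)$. The auxiliary isotopies in the proof of Proposition \ref{prop:nondisp} lift to $\widetilde M$. That proof then shows that, for every Hamiltonian isotopy $\phi_s$ of $\widetilde M$ and every $j$, the pair $(\widetilde L_0,\phi_1(\widetilde L_1))$ is not $\xi_j$-separated. By Step 3, at least $q$ different components of the path space contain intersection points.

For transverse pairs, the parity of the number of intersection points in a given component is invariant under smooth isotopy. For $(\widetilde L_0,\widetilde L_1)$ this number is $0$ or $2$. So if $\phi_1(\widetilde L_1)$ is transverse to $\widetilde L_0$, there are at least $2q$ intersection points. Finally, (\ref{eq:shrink}) transfers this bound to the completion of $\widetilde X$. \qed

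\begin{thebibliography}{Mum71}

\bibitem[AIS26]{AIS26}
D.~\'Alvarez-Gavela, K.~Igusa, and M.~G. Sullivan.
\newblock Legendrian and Lagrangian higher torsion.
\newblock arXiv:2603.28007, 2026.

\bibitem[AK18]{AK18}
M.~Abouzaid and T.~Kragh.
\newblock Simple homotopy equivalence of nearby Lagrangians.
\newblock {\em Acta Math.}, 220:207--237, 2018.

\bibitem[AS10]{AS10}
M.~Abouzaid and P.~Seidel.
\newblock An open string analogue of Viterbo functoriality.
\newblock {\em Geom. Topol.}, 14:627--718, 2010.

\bibitem[Bus92]{Bus92}
P.~Buser.
\newblock {\em Geometry and spectra of compact Riemann surfaces}.
\newblock Birkh\"auser, Boston, 1992.

\bibitem[Cha15]{Cha15}
F.~Charette.
\newblock Quantum Reidemeister torsion, open Gromov-Witten invariants and a spectral sequence of Oh.
\newblock arXiv:1503.00460, 2015.

\bibitem[EG98]{EG98}
Y.~Eliashberg and M.~Gromov.
\newblock Lagrangian intersection theory: finite-dimensional approach.
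\newblock {\em Amer. Math. Soc. Transl. Ser. 2}, 186:27--118, 1998.

\bibitem[ES70]{ES70}
C.~J. Earle and A.~Schatz.
\newblock Teichm\"uller theory for surfaces with boundary.
\newblock {\em J. Differential Geom.}, 4:169--185, 1970.

\bibitem[ES19]{ES19}
T.~Ekholm and V.~Shende.
\newblock Skeins on branes.
\newblock arXiv:1901.08027, 2019.

\bibitem[FM12]{FM12}
B.~Farb and D.~Margalit.
\newblock {\em A primer on mapping class groups}.
\newblock Princeton University Press, 2012.

\bibitem[Fuk97]{Fuk97}
K.~Fukaya.
\newblock The symplectic $s$-cobordism conjecture: a summary.
\newblock In {\em Geometry and physics (Aarhus, 1995)}, pages 209--219. Dekker, New York, 1997.

\bibitem[Har11]{Har11}
R.~M. Harris.
\newblock Distinguishing between exotic symplectic structures.
\newblock arXiv:1102.0517, 2011.

\bibitem[Kea20]{Kea20}
A.~Keating.
\newblock Families of monotone Lagrangians in Brieskorn--Pham hypersurfaces.
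\newblock arXiv:2002.00286, 2020.

\bibitem[Kim25]{Kim25}
Y.~Kim.
\newblock Simple homotopy theory for Fukaya categories.
\newblock arXiv:2509.05856, 2025.

\bibitem[Lee03]{Lee03}
Y.-J. Lee.
\newblock Non-contractible periodic orbits, Gromov invariants, and Floer-theoretic torsions.
\newblock arXiv:math/0308185, 2003.

\bibitem[Lee05]{Lee05}
Y.-J. Lee.
\newblock Reidemeister torsion in Floer-Novikov theory and counting pseudo-holomorphic tori. I.
\newblock {\em J. Symplectic Geom.}, 3:221--311, 2005.

\bibitem[Liu02]{Liu02}
C.-C.~M. Liu.
\newblock Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov-Witten invariants for an $S^1$-equivariant pair.
\newblock arXiv:math/0210257, 2002.

\bibitem[Mil58]{Mil58}
J.~Milnor.
\newblock On the existence of a connection with curvature zero.
\newblock {\em Comment. Math. Helv.}, 32:215--223, 1958.

\bibitem[Mil66]{Mil66}
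J.~Milnor.
\newblock Whitehead torsion.
\newblock {\em Bull. Amer. Math. Soc.}, 72:358--426, 1966.

\bibitem[MS04]{MS04}
D.~McDuff and D.~Salamon.
\newblock {\em $J$-holomorphic curves and symplectic topology}.
\newblock American Mathematical Society, Providence, RI, 2004.

\bibitem[MS21]{MS21}
C.~Y. Mak and I.~Smith.
\newblock Non-displaceable Lagrangian links in four-manifolds.
\newblock {\em Geom. Funct. Anal.}, 31:438--481, 2021.

\bibitem[Mum71]{Mum71}
D.~Mumford.
\newblock A remark on Mahler's compactness theorem.
\newblock {\em Proc. Amer. Math. Soc.}, 28:289--294, 1971.

\bibitem[Oh97]{Oh97}
Y.-G. Oh.
\newblock Gromov-Floer theory and disjunction energy of compact Lagrangian embeddings.
\newblock {\em Math. Res. Lett.}, 4:895--905, 1997.

\bibitem[Sei08]{Sei08}
P.~Seidel.
\newblock {\em Fukaya categories and Picard-Lefschetz theory}.
\newblock European Mathematical Society, Z\"urich, 2008.

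\bibitem[SU82]{SU82}
J.~Sacks and K.~Uhlenbeck.
\newblock Minimal immersions of closed Riemann surfaces.
\newblock {\em Trans. Amer. Math. Soc.}, 271:639--652, 1982.

\bibitem[Sul02]{Sul02}
M.~G. Sullivan.
\newblock $K$-theoretic invariants for Floer homology.
\newblock {\em Geom. Funct. Anal.}, 12:810--872, 2002.

\bibitem[SY79]{SY79}
R.~Schoen and S.-T. Yau.
\newblock Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature.
\newblock {\em Ann. of Math.}, 110:127--142, 1979.

\end{thebibliography}
\end{document}
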